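\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\sS}{{\mathcal S}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\sZ}{{\mathcal Z}}
\renewcommand{\L}{{\mathbb L}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\0}{\emptyset}
\newcommand{\Sm}{{\mathbf{Sm}}}
\newcommand{\cn}{{\tilde{c}_1}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\vdim}{vdim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\im}{im}
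\DeclareMathOperator*{\colim}{colim}

\begin{document}
\setcounter{tocdepth}{1}

\title[A moving lemma over an arbitrary field]{A moving lemma for algebraic cobordism over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, over any field and with integer coefficients, the algebraic cobordism of a smooth quasi-projective scheme can be presented by generators and relations that are transverse to a given finite set of smooth subschemes. Resolution of singularities is not used. This gives pull-back maps for all morphisms of smooth quasi-projective schemes, and extends Levine's moving lemma for pseudo-divisors, in the case of simple normal crossings, from characteristic zero to all fields. Without the normal crossing hypothesis, that lemma is false over every imperfect field.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
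The algebraic cobordism $\Omega_*(X)$ of Levine and Morel \cite{LM} is generated by smooth varieties, projective over $X$ and equipped with line bundles. The definition makes sense over any field. To pull back along a closed immersion, however, one must first move both the generators and the relations into a position where they can be intersected. In characteristic zero this is done by Levine's moving lemma \cite[theorem 5.11]{Le}, which extends \cite[theorem 6.4.12]{LM}. Given pseudo-divisors $D_1,\ldots,D_r$ on $X$, he forms a refined group from the cycles on which the $D_i$ satisfy a normal crossing condition, and proves that the forgetful maps
\begin{equation}\label{eqn:Forget}
\Omega_*(X)_{D_1,\ldots,D_r}\to\Omega_*(X)_{D_1,\ldots,D_{r-1}}\to\cdots\to\Omega_*(X)
\end{equation}
are isomorphisms. His proof rests on resolution of singularities and, as he points out, would carry over to a perfect field that admits resolution.

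In positive characteristic the theory has mostly been developed with a larger supply of generators. Lowrey and Sch\"urg \cite{LS} replaced smooth varieties by quasi-smooth derived schemes, for which pull-back is a fiber product, and recovered $\Omega_*$ in characteristic zero. Annala constructed such theories over general bases \cite{AnBase}, and showed that over a perfect field of characteristic $p$ they are generated by smooth varieties once $p$ is inverted \cite{AnSpivak}. Very recently, resolution of singularities in positive characteristic has been announced (it was made public by Bhatt and Koll\'ar; see the account in \cite[\S1]{CD}), and Buchanan \cite{Bu} has outlined a comparison of geometric cobordism with $\mathrm{MGL}^{2*,*}$ for smooth schemes over a perfect field. We use neither announcement. Over an imperfect field, resolution only produces regular varieties, and this obstacle is real: \eqref{eqn:Forget} fails to be surjective for a suitable closed point of $\P^1$ (example~\ref{ex:Imperfect}).

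Here we prove a moving lemma that holds over every field $k$, with integer coefficients, and that achieves transversality rather than normal crossings. Let $X$ be any quasi-projective $k$-scheme and let $\sS$ be a finite set of smooth locally closed subschemes of $X$. We define a group $\Omega^*(X;\sS)$ in the manner of Levine and Morel, using the projective quasi-smooth morphisms $W\to X$ for which $W\times_XS$ is smooth for all $S\in\sS$. Our main result, theorem~\ref{thm:Moving}, is that the forgetful map
\[
\Omega^*(X;\sS)\to\Omega^*(X;\sS')
\]
is an isomorphism for every subset $\sS'\subset\sS$. The principal difficulty is injectivity. For $X$ smooth, and still over an arbitrary field, the theorem has the following consequences.
\begin{enumerate}
\item $\Omega_*(X)$ is presented by the generators and relations that are transverse to $\sS$. It is also unchanged if one allows derived cycles (theorem~\ref{thm:Transverse}). As far as we know, the first statement is new even in characteristic zero; for generators, and assuming resolution, see \cite[\S3.3]{LM}.
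\item Levine--Morel cobordism has products, and pull-back maps for all morphisms of smooth quasi-projective $k$-schemes (proposition~\ref{prop:Pullback}). It is determined by its values on smooth schemes over the prime field (proposition~\ref{prop:Continuity}).
\item The maps \eqref{eqn:Forget} are isomorphisms when $D_1+\cdots+D_r$ has simple normal crossings (theorem~\ref{thm:Pseudo}).
\end{enumerate}

The proof measures the failure of transversality by the codimension of the locus where it occurs. We show that each cycle $W$ is a divisor in a cycle $B$ for which this codimension is larger by one. We then show that the first Chern class of $O_B(W)$ is independent of $B$, using only relations in which the codimension is again larger. The first step starts by blowing up the cycle in an ambient space. This device goes back to the linkage used by Hironaka \cite{Hi} for smoothing cycles; it appears in Koll\'ar--Voisin \cite{KV}, and Chen--Ding \cite[theorem 3.1]{CD} use it to lower the fiber dimension of an l.c.i.\ morphism. The idea of turning a subvariety into a zero locus by blowing up smaller centers is also found in \cite{KV}. The plan of inverting a forgetful map by ``distinguished liftings'' is that of \cite{LM,Le}.

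Throughout, $k$ is a field, $\Sm_k$ is the category of smooth quasi-projective $k$-schemes, and $(F_\L,\L_*)$ is the universal formal group law. The projective bundle $\P(\sV)$ parametrizes lines in $\sV$.

Section~\ref{sec:Refined} sets up the refined groups. The cycles $B$, which we call fillings, are constructed in section~\ref{sec:Fillings}, and the moving lemma is proved in section~\ref{sec:Moving}. Pull-back maps are treated in section~\ref{sec:Pullback} and Levine's groups in section~\ref{sec:Pseudo}. Section~\ref{sec:Intersection} contains the intersection map and the counterexample.

Two limitations should be stated. For singular $X$ our groups are cohomological and differ from $\Omega_*(X)$, so we do not reprove Levine's theorem in that case; in its full generality that theorem implies a form of resolution (remark~\ref{rem:Alteration}). Also, we do not prove homotopy invariance in positive characteristic; we only reduce it to the prime field (remark~\ref{rem:Prime}).

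\section{Refined cobordism}\label{sec:Refined}

\subsection{Derived schemes}\label{subsec:Derived}
Our derived schemes have quasi-projective truncation, and finitely many non-zero homotopy sheaves, all coherent. Points, dimension and ampleness refer to the truncation, and proper morphisms are called projective. Before section~\ref{sec:Pseudo}, all fiber products, intersections and zero loci $Z(s)$ are derived. A {\em virtual divisor} $E\subset B$ is the zero locus of an arbitrary section of a line bundle, denoted $O(E)$. We write $H^i$ for $\pi_{-i}R\Gamma$, and use the following standard facts.

\smallskip\noindent
(D1) Let $A$ be an ample line bundle and $\sV$ a vector bundle on $W$. Then $\sV\otimes A^n$ is globally generated for $n\gg0$, some power of $A$ defines an immersion in a projective space, and each finite subset of $W$ lies in an affine open subscheme $W_g=\{g\neq0\}$, with $g$ a section of a power of $A$ (see \cite{AnAmple}). For a section $g$ of $A$, the group $H^i(W_g,\sV)$ is the colimit of the $H^i(W,\sV\otimes A^n)$ under multiplication by $g$.

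\smallskip\noindent
(D2) Let $Z\to P$ be a quasi-smooth closed immersion with normal bundle $N$. The blow-up $\Bl_ZP\to P$ is projective and quasi-smooth, is an isomorphism away from $Z$, and commutes with base change. Its exceptional divisor is $\P(N)$, with normal bundle $O(-1)$ \cite[theorem 4.1.5]{KR}.

\smallskip\noindent
(D3) The push-out $Y=B\amalg_WB'$ of two closed immersions exists, although it need not be quasi-projective. Giving a connective quasi-coherent module, or a line bundle, on $Y$ is equivalent to giving one on each of $B$ and $B'$, together with an identification of their pull-backs to $W$ \cite[\S\S16.1, 16.2]{Lu}.

\smallskip
Let $W\to X$ be projective. By (D1), there is a closed immersion of $W$ in $P=X\times\P^{n_1}\times\cdots\times\P^{n_j}$ such that a prescribed finite set of line bundles on $W$ extends to $P$. We call $P$ an {\em ambient space} carrying these bundles. Suppose $P$ carries $L$, and $Z=Z(s)$ for a section $s$ of $L$ on $W$. Let $Q=\P(O_P\oplus L)$, which contains $P=\P(O_P)$ as a divisor. The line spanned by $(1,s)$ defines a closed immersion $W\to Q$ with $W\cap P=Z$, which we call the {\em standard lifting} for $Z$.

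\subsection{Levels}
Fix a quasi-projective $k$-scheme $X$ and a finite set $\sS$ of locally closed subschemes of $X$, each smooth over $k$. If $W\to X$ is quasi-smooth and $S\in\sS$, then $W_S:=W\times_XS$ is quasi-smooth over $k$.

For $V$ quasi-smooth over $k$, let $\Sing V$ be the closed subset where $V$ is not smooth over $k$, and let $\vdim V$ be the virtual dimension. Let $s$ be a section of a vector bundle on $V$. The triangle of cotangent complexes shows that $Z(s)$ is smooth at a geometric point $z$ if and only if $V$ is smooth at $z$ and $ds$ is surjective at $z$.

\begin{definition}
Let $q$ be an integer. A quasi-smooth morphism $W\to X$ has {\em level $q$} if
\[
\dim\Sing V\le\vdim V-q
\]
for each $S\in\sS$ and each connected component $V$ of $W_S$; here $\dim\0=-\infty$. It has level $\infty$, or is {\em transverse} to $\sS$, if all the $W_S$ are smooth.
\end{definition}

Level $q+1$ implies level $q$, and every $W$ has level $q$ for $q\ll0$. If $W$ has level $q$ and $W'\to W$ is smooth, then $W'$ has level $q$. In particular, ambient spaces are transverse.

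\begin{lemma}\label{lem:Divisor}
Let $B\to X$ be quasi-smooth and let $E\subset B$ be a virtual divisor. If $E$ has level $q$ and $B\setminus E$ has level $q+1$, then $B$ has level $q+1$.
\end{lemma}

\begin{proof}
We have $\Sing B_S\subset\Sing E_S\cup\Sing(B_S\setminus E_S)$, and $\vdim B_S=\vdim E_S+1$ along $E_S$.
\end{proof}

A finite dimensional subspace $\Lambda\subset H^0(W,\sV)$ {\em generates $1$-jets} if $\Lambda_{\bar k}$ maps onto $\sV_x/\mathfrak m_x^2\sV_x$ at each $\bar k$-point $x$ of the truncation. This property passes to locally closed subschemes. If $\Lambda$ generates the $1$-jets of a line bundle and $\Lambda'$ generates a vector bundle, then $\Lambda\cdot\Lambda'$ generates the $1$-jets of the tensor product. Thus by (D1), $\sV\otimes A^n$ has a space of sections generating $1$-jets if $A$ is ample and $n\gg0$.

\begin{lemma}\label{lem:Bertini}
Suppose $k$ is infinite. Let $W$ have level $q\le\infty$, let $s$ be a section of $\sV$ and let $\Lambda\subset H^0(W,\sV)$ generate $1$-jets. Then $Z(s+\lambda)$ has level $q$ for general $\lambda\in\Lambda$.
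\end{lemma}

\begin{proof}
Let $V$ be a component of $W_S$, let $n=\vdim V$ and let $r$ be the rank of $\sV$ on $V$. At a smooth point of $V$, the condition that $s+\lambda$ vanishes with non-surjective differential has codimension at least $n+1$ in $\Lambda$. Hence $\Sing(V\cap Z(s+\lambda))\subset\Sing V\cap Z(s+\lambda)$ for general $\lambda$. Vanishing at a point is a condition of codimension $r$, so for general $\lambda$ the last set has dimension at most $\dim\Sing V-r$.
\end{proof}

\subsection{The refined groups}
Let $q\le\infty$. A {\em cycle of level $q$} is a tuple $(W,L_1,\ldots,L_m)$, where $W\to X$ is projective, quasi-smooth and of level $q$, and the $L_i$ are line bundles on $W$. Cycles are taken up to equivalence over $X$ and reordering of the $L_i$. Let $\sZ_q$ be the free $\L_*$-module on the cycles with $W$ connected and non-empty; any other cycle stands for the sum of its components. For $a\in\L_j$, the element $a\cdot(W,L_1,\ldots,L_m)$ has degree $m-j-\dim(W/X)$, where $\dim(W/X)$ is the virtual relative dimension.

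We attach a variable $x_L$ to each line bundle, write $[W;x_{L_1}\cdots x_{L_m}]$ for $(W,L_1,\ldots,L_m)$, and extend this notation to power series over $\L_*$.

\begin{definition}
$\Omega^*_q(X;\sS)$ is the quotient of the $\L_*$-module $\sZ_q$ by the following relations, in which $\mu$ is any monomial in the $x_L$.

\smallskip\noindent
(Dim) $(W,L_1,\ldots,L_m)=0$ if $m>\dim W$.

\noindent
(Sect) $[W;x_{O(Z)}\mu]=[Z;\mu]$ for each virtual divisor $Z\subset W$ of level $q$.

\noindent
(FGL) $[W;x_{L\otimes M}\mu]=[W;F_\L(x_L,x_M)\mu]$.

\smallskip\noindent
The sum in (FGL) is finite by (Dim). We set $\Omega^*(X;\sS):=\Omega^*_\infty(X;\sS)$.
\end{definition}

There are forgetful maps $\Omega^*_{q+1}(X;\sS)\to\Omega^*_q(X;\sS)$, and
\begin{equation}\label{eqn:Colimit}
\Omega^*(X;\0)=\colim_{q\to-\infty}\Omega^*_q(X;\sS).
\end{equation}

Write $F_\L(u,v)=v+uU(u,v)$. Then $U(u,0)=1$, so $U$ is invertible. Let $W$ have level $q$. A {\em cut} for a line bundle $L$ on $W$ consists of a line bundle $A$ and virtual divisors $H,H'\subset W$ of level $q$ with $O(H)=L\otimes A$ and $O(H')=A$. Since $u=(F_\L(u,v)-v)U(u,v)^{-1}$, the relations (FGL) and (Sect) give
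\begin{equation}\label{eqn:Cut}
[W;x_L\mu]=[H;U(x_L,x_A)^{-1}\mu]-[H';U(x_L,x_A)^{-1}\mu].
\end{equation}
Suppose $W\ne\0$. If $k$ is infinite, lemma~\ref{lem:Bertini} provides cuts with $H$ and $H'$ of smaller dimension than $W$: take $A$ sufficiently ample and the two sections general. If $\sS=\0$, such cuts exist over any field, since (D1) gives sections that do not vanish at a chosen closed point of each irreducible component.

\begin{lemma}\label{lem:Dim}
Suppose that $k$ is infinite or that $\sS=\0$. Let $\phi$ be an $\L_*$-linear map on $\sZ_q$. Suppose that, for each $W$ and each finite set of line bundles on $W$, we have $\phi[W;\mu]=0$ for almost all monomials $\mu$ in the corresponding variables. If $\phi$ respects {\rm(Sect)} and {\rm(FGL)}, then it respects {\rm(Dim)}.
\end{lemma}

\begin{proof}
The hypotheses imply that $\phi$ respects \eqref{eqn:Cut}. Suppose $m>\dim W$, and take a cut for $L_1$ with $H,H'$ of smaller dimension. Each term on the right of \eqref{eqn:Cut} has at least $m-1$ line bundles, so we conclude by induction on $\dim W$.
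\end{proof}

\subsection{Cycles of high level}
The next argument is modelled on the construction of Chern class operators in \cite{LP}.

\begin{proposition}\label{prop:High}
Suppose $k$ is infinite and $q\ge d+2+\dim X$. Then $\Omega^{-d}(X;\sS)\to\Omega^{-d}_q(X;\sS)$ is an isomorphism.
\end{proposition}

\begin{proof}
We allow $q=\infty$. Let $\Gamma_n$ be the abelian group defined by those generators and relations of $\Omega_q^{-d}(X;\sS)$ that involve only derived schemes with $\dim(W/X)\le n$, so that $\Omega_q^{-d}(X;\sS)=\colim\Gamma_n$. If $\dim(W/X)\le d+1$, then $\vdim W_S<q$, and level $q$ is the same as transversality. Thus $\Gamma_{d+1}$ does not depend on $q$, and it suffices to construct an inverse $\psi$ to $\Gamma_{n-1}\to\Gamma_n$ for $n\ge d+2$.

Let $\eta=a\cdot(W,L_1,\ldots,L_m)$ be a generator with $\dim(W/X)=n$. Then $m\ge n-d\ge2$. Choose an index $i$ and a cut for $L_i$, and let $\psi(\eta)\in\Gamma_{n-1}$ be given by the right-hand side of \eqref{eqn:Cut}.

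Let $(A,H,H')$ be any cut for $L_i$, and let $j\neq i$. By lemma~\ref{lem:Bertini}, a general sufficiently ample cut $(A',K,K')$ for $L_j$ is such that the four intersections of $H$ or $H'$ with $K$ or $K'$ have level $q$. Apply \eqref{eqn:Cut}, in $\Gamma_{n-1}$, to each of $H,H',K,K'$. This turns the two resulting values of $\psi(\eta)$ into the same alternating sum over the four intersections. Any two cuts for $L_i$ can be compared in this way with one cut for $L_j$. Hence $\psi(\eta)$ depends neither on the cut nor on $i$.

We check the relations on $W$. For (Dim), use a cut with $H,H'$ of smaller dimension. In (FGL) and (Sect), the monomial $\mu$ has at least one factor $x_{M'}$, and we use one cut for $M'$ in all the terms on $W$. Then (FGL) on $W$ becomes (FGL) on $H$ and $H'$. For (Sect), take the cut general, so that $H\cap Z$ and $H'\cap Z$ have level $q$. The required identity then follows from (Sect) on $H$ and $H'$ and from \eqref{eqn:Cut} on $Z$. Thus $\psi$, extended by the identity on the remaining generators, is well defined. By \eqref{eqn:Cut} it is the desired inverse.
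\end{proof}

\section{Fillings}\label{sec:Fillings}
In this section $k$ is infinite, $q$ is an integer, and $W\to X$ is projective and quasi-smooth of level $q$.

\begin{definition}
A {\em filling} of $W$ is a projective quasi-smooth $B\to X$ of level $q+1$, together with a closed immersion over $X$ of $W$ as a virtual divisor in $B$. We write $N_B$ for the line bundle $O_B(W)_{|W}$.
\end{definition}

\subsection{Modifying a filling}
Let $B$ be a filling and let $C\subset W$ be a virtual divisor of level $q$. Let $\pi:\tilde B\to B$ be the blow-up along $C$, with exceptional divisor $E$. The strict transform of $W$ is $\Bl_CW=W$; it is a virtual divisor in $\tilde B$, and $\pi^*W=W+E$. As $E$ is a $\P^1$-bundle over $C$, lemma~\ref{lem:Divisor} shows that $\tilde B$ is again a filling of $W$. We have
\begin{equation}\label{eqn:Normal}
O(E)_{|W}=O_W(C),\qquad N_{\tilde B}=N_B\otimes O_W(-C).
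\end{equation}

Suppose now that $C=W\cap Z(g)$ for a section $g$ of a line bundle $A$ on $B$, and let $w$ be the section defining $W$. Then $\tilde B$ is the locus in $\P(O(W)\oplus A)$ where $(w,g)$ lies in the tautological line. If $t$ defines $E$, we have
\[
w=tw',\qquad g=tg',
\]
where $w'$ defines $W\subset\tilde B$, $g'$ is a section of $A':=\pi^*A\otimes O(-E)$, and $w'$ and $g'$ have no common zero. In particular, $g'$ trivializes $A'$ on $W$.

\begin{lemma}\label{lem:Contract}
In this situation, suppose that $\Lambda\subset H^0(B,A(-W))$ generates $1$-jets.\\
(1) The space $\Lambda'=kg'+w'\Lambda$ generates $A'$, and generates $1$-jets on $\tilde B\setminus W$.\\
(2) If $M$ is a line bundle on $\tilde B$ that is ample on $W$, then $M\otimes A^{\prime n}$ is ample over $X$ for $n\gg0$.
\end{lemma}

\begin{proof}
The common zeros of $w'\Lambda$ are the points of $W$, and $g'$ does not vanish there. The complement $\tilde B\setminus W$ is closed in the total space of $A(-W)$, and after division by $w'$ the space $\Lambda'$ is spanned by $\Lambda$ and the fiber coordinate $g'/w'$. This proves (1).

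Consider the proper morphism $\tilde B\to X\times\P(\Lambda^{\prime\vee})$ given by $\Lambda'$. Each fiber is either contained in $W$ as a set or disjoint from $W$, and in the second case it is finite by (1). So $M$ is ample on all fibers, hence ample for this morphism, and (2) follows.
\end{proof}

\subsection{Existence of fillings}

\begin{lemma}\label{lem:ZeroLocus}
Let $B$ be a filling of $W$, let $\sV$ be a vector bundle on $B$, and let $s$ be a section of $\sV_{|W}$ such that $Z=Z(s)$ has level $q$. Then $Z$ has a filling $B'$ with a morphism $B'\to B$ extending $Z\to W$.
\end{lemma}

\begin{proof}
Let $\partial s\in H^1(B,\sV(-W))$ be the obstruction to extending $s$. By (D1), some ample line bundle $A_0$ has sections $g_1,\ldots,g_n$ such that the $B_{g_i}$ are affine and cover $B$. After passing to powers, we may assume that $g_i\cdot\partial s=0$ for all $i$. Let $A=A_0^{N+1}$, with $N$ so large that $A_0^N$ and $A(-W)$ have spaces of sections $\Lambda_0$ and $\Lambda$ generating $1$-jets, and $\sV\otimes A(-W)$ is generated by a finite dimensional space $\Lambda_1$. The space $\sum_ig_i\Lambda_0$ generates the $1$-jets of $A$. By lemma~\ref{lem:Bertini}, it contains a section $g$ for which $C=W\cap Z(g)$ has level $q$. Note that $g\cdot\partial s=0$.

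Form $\tilde B$ as above. Since $w=tw'$, the obstruction to extending $s$ from $W$ to $\tilde B$ is $t\cdot\pi^*\partial s$. The obstruction to extending $g's$ is therefore
\[
g't\cdot\pi^*\partial s=\pi^*(g\cdot\partial s)=0.
\]
Let $f\in H^0(\tilde B,\sV\otimes A')$ extend $g's$. The sections in $w'\Lambda_1\cdot\Lambda'\subset H^0(\tilde B,\sV\otimes A^{\prime2})$ vanish on $W$, and generate $1$-jets on $\tilde B\setminus W$ by lemma~\ref{lem:Contract}. Take a general such section $\lambda$, and let $B'=Z(g'f+\lambda)\subset\tilde B$. Then $B'\cap W=Z(g^{\prime2}s)=Z$, so $Z$ is a virtual divisor in $B'$. By lemma~\ref{lem:Bertini}, $B'\setminus Z$ has level $q+1$, and by lemma~\ref{lem:Divisor}, so does $B'$.
\end{proof}

\begin{proposition}\label{prop:Existence}
$W$ has a filling.
\end{proposition}

\begin{proof}
Choose an ambient space $W\subset P$. This immersion is quasi-smooth; let $N_0$ be its normal bundle. A twist of $N_0$ by a line bundle from $P$ is globally generated, and so defines a morphism $\varphi:W\to\Gr$ to a disjoint union of Grassmannians. Let $P'=P\times\Gr\times\P^1$, and embed $W$ by the composition
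\[
W=W\times0\to W\times\P^1\to W\times\Gr\times\P^1\to P',
\]
where the second map is given by the graph of $\varphi$. The normal bundle $N$ of $W$ in $P'$ has a filtration $O_W=N_1\subset N_2\subset N$, with $N_2/N_1=\varphi^*T_{\Gr}$ and $N/N_2=N_0$. Both of these quotients extend to vector bundles on $P'$.

The exceptional divisor $\P(N)$ of $B_0=\Bl_WP'$ is smooth over $W$, hence of level $q$, and its complement is smooth over $X$. By lemma~\ref{lem:Divisor}, $B_0$ is a filling of $\P(N)$. The bundle $O(1)$ extends to $B_0$, as the dual of $O_{B_0}(\P(N))$. Now $\P(N_2)\subset\P(N)$ is the zero locus of a section of $(N/N_2)(1)$, and $W=\P(N_1)\subset\P(N_2)$ is the zero locus of a section of $(N_2/N_1)(1)$. Both loci have level $q$, so two applications of lemma~\ref{lem:ZeroLocus} finish the proof.
\end{proof}

Since $X$ and $\sS$ are arbitrary, we can obtain fillings with further properties by changing the base.

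\begin{lemma}\label{lem:Pairs}
Let $L_1,\ldots,L_m$ be line bundles on $W$ and let $Z\subset W$ be a virtual divisor of level $q$, possibly empty. There is a filling $B$ of $W$ to which the $L_i$ extend, and a virtual divisor $H\subset B$ of level $q+1$ with $H\cap W=Z$. In particular, $H$ is a filling of $Z$.
\end{lemma}

\begin{proof}
Take an ambient space $P$ carrying $O(Z)$ and the $L_i$, and let $W\to Q$ be the standard lifting for $Z$. This morphism is quasi-smooth, and has level $q$ for the set of subschemes $Q_S,P_S$ of $Q$, $S\in\sS$. Let $B\to Q$ be a filling for this set, and put $H=B\times_QP$.
\end{proof}

\section{A moving lemma}\label{sec:Moving}

\subsection{Distinguished liftings}
We keep the assumptions of section~\ref{sec:Fillings}.

\begin{definition}
Let $\eta=(W,L_1,\ldots,L_m)$ be a cycle of level $q$, with $W$ not necessarily connected. A {\em distinguished lifting} of $\eta$ is an element
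\[
(B,O_B(W),\tilde L_1,\ldots,\tilde L_m)\in\Omega^*_{q+1}(X;\sS),
\]
where $B$ is a filling of $W$ and $\tilde L_i$ extends $L_i$.
\end{definition}

Distinguished liftings exist by lemma~\ref{lem:Pairs}. To compare two of them, we glue the two fillings along $W$ and fill the result.

\begin{lemma}\label{lem:Gluing}
Two distinguished liftings of $\eta$, with fillings $B$ and $B'$, are equal provided that\\
(a) $N_{B'}$ extends to $B$ and $N_B$ extends to $B'$, and\\
(b) there are line bundles on $B$ and $B'$, ample over $X$, whose restrictions to $W$ are isomorphic.
\end{lemma}

\begin{proof}
Let $Y=B\amalg_WB'$. By (b) and (D3), $Y$ has a line bundle that is ample over $X$, so $Y$ is projective over $X$. By (a), there are line bundles $K,K'$ on $Y$ with $K_{|B}=O_B(W)$ and $K'_{|B'}=O_{B'}(W)$. The two extensions of each $L_i$ also glue. Take an ambient space $Y\subset P$ carrying all these bundles, and let $\mu$ be the monomial formed from the extensions of the $L_i$ to $P$.

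Let $B\to Q=\P(O_P\oplus K)$ and $B'\to Q'=\P(O_P\oplus K')$ be the standard liftings for $W\subset B$ and $W\subset B'$, so that $B\cap P=W=B'\cap P$. Let $R=Q\amalg_PQ'$. This is the union of the two axes in $Q\times_PQ'$, hence a quasi-projective scheme. The standard liftings glue to a closed immersion $Y\to R$, and (D3), applied to the $O_R$-module $O_Y$, gives
\[
Y\times_RQ=B,\qquad Y\times_RQ'=B',\qquad Y\times_RP=W.
\]
The immersions $B\to Q$ and $B'\to Q'$ are quasi-smooth. Quasi-smoothness can be checked on the fibers of the cotangent complex, so $Y\to R$ is quasi-smooth. It has level $q$ for the set of subschemes $Q_S,Q'_S,P_S$ of $R$, $S\in\sS$.

Apply proposition~\ref{prop:Existence} over $R$, and let $T$, $T'$ and $H$ be the pull-backs of the resulting filling of $Y$ to $Q$, $Q'$ and $P$. These three are projective and quasi-smooth of level $q+1$ over $X$. In $T$ we have the virtual divisors $B$ and $H$, both of level $q+1$, with $B\cap H=W$. Hence (Sect) gives
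\[
[B;x_{O_B(W)}\mu]=[T;x_{O(B)}x_{O(H)}\mu]=[H;x_{O_H(W)}\mu]
\]
in $\Omega^*_{q+1}(X;\sS)$. In the same way, $T'$ shows that the last term is equal to $[B';x_{O_{B'}(W)}\mu]$.
\end{proof}

\begin{lemma}\label{lem:GoodFilling}
Let $\Pi\subset\Pic(W)$ be a finitely generated subgroup and let $A\in\Pi$ be ample. There is a filling $B_1$ of $W$ such that\\
(1) all elements of $\Pi$ extend to $B_1$,\\
(2) $N_{B_1}$ is a power of $A$, and\\
(3) each ample $M\in\Pi$ has a positive power that extends to a line bundle on $B_1$, ample over $X$.
\end{lemma}

\begin{proof}
Start with a filling to which $\Pi$ extends. Blow it up along the intersection of $W$ with a general, sufficiently ample divisor. By lemma~\ref{lem:Contract}(2), this gives a filling $B_0$ to which $\Pi$ extends, and on which each ample $M\in\Pi$ has an extension $\tilde M$ that is ample over $X$.

For $n\gg0$, lemma~\ref{lem:Bertini} gives a virtual divisor $C\subset W$ of level $q$ with $O_W(C)=N_{B_0}\otimes A^n$. Let $\pi:B_1\to B_0$ be the blow-up along $C$. Then (1) is clear, and $N_{B_1}=A^{-n}$ by \eqref{eqn:Normal}. The bundle $O_W(C)$ has an extension $K$ to $B_0$, and $\pi^*K\otimes O(-E)$ is $\pi$-ample and trivial on $W$. For $j\gg0$, its product with $\pi^*\tilde M^j$ is ample over $X$ and extends $M^j$.
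\end{proof}

\begin{proposition}\label{prop:Unique}
Any two distinguished liftings of $\eta$ are equal.
\end{proposition}

\begin{proof}
Let $B,B'$ be the two fillings, and let $A,A'$ be the restrictions to $W$ of ample line bundles on $B,B'$. Let $\Pi$ be generated by $A$, $A'$, $N_B$, $N_{B'}$ and the $L_i$. Lemma~\ref{lem:GoodFilling} gives fillings $B_1$ for $(\Pi,A)$ and $B_1'$ for $(\Pi,A')$; extend the $L_i$ to both. Each of the pairs $(B,B_1)$, $(B_1,B_1')$ and $(B_1',B')$ satisfies the hypotheses of lemma~\ref{lem:Gluing}. Indeed, (a) follows from (1) and (2), and (b) follows from (3), using a power of $A$ for the first two pairs and a power of $A'$ for the third.
\end{proof}

\subsection{The proof of the moving lemma}

\begin{proposition}\label{prop:Step}
If $k$ is infinite, then $\Omega^*_{q+1}(X;\sS)\to\Omega^*_q(X;\sS)$ is an isomorphism for each integer $q$.
\end{proposition}

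\begin{proof}
Let $\Phi:\sZ_q\to\Omega^*_{q+1}(X;\sS)$ be the $\L_*$-linear map that sends a connected cycle to its distinguished lifting. A disjoint union of fillings is a filling, so by proposition~\ref{prop:Unique} the value of $\Phi$ on any cycle may be computed from any filling to which its line bundles extend.

Given finitely many line bundles on $W$, we may use one filling $B$ for all monomials in them. The relations (Dim) and (FGL) on $B$ then show that $\Phi$ kills almost all of these monomials and respects (FGL). For (Sect), take $B$ and $H$ as in lemma~\ref{lem:Pairs}. Then
\[
\Phi[W;x_{O(Z)}\mu]=[B;x_{O(W)}x_{O(H)}\mu]=[H;x_{O_H(Z)}\mu]=\Phi[Z;\mu].
\]
By lemma~\ref{lem:Dim}, $\Phi$ descends to $\Omega^*_q(X;\sS)$.

The identity $[B;x_{O(W)}\mu]=[W;\mu]$ is an instance of (Sect) in $\Omega^*_q(X;\sS)$. If $W$ has level $q+1$, it is also an instance of (Sect) in $\Omega^*_{q+1}(X;\sS)$. Thus $\Phi$ is a two-sided inverse to the forgetful map.
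\end{proof}

\begin{theorem}\label{thm:Moving}
Let $k$ be any field, let $X$ be a quasi-projective $k$-scheme, and let $\sS'\subset\sS$ be finite sets of locally closed subschemes of $X$ that are smooth over $k$. Then the forgetful map $\Omega^*(X;\sS)\to\Omega^*(X;\sS')$ is an isomorphism.
\end{theorem}

\begin{proof}
We may take $\sS'=\0$. For infinite $k$, the result follows in each degree from propositions~\ref{prop:High} and \ref{prop:Step} and from \eqref{eqn:Colimit}.

Let $k$ be finite, and let $k'/k$ have degree $n$. For both $\sS$ and $\0$ we have the base change to $X_{k'}$ and the push-forward from $X_{k'}$, and these commute with the forgetful map. Embedding $\Spec k'$ as a divisor in $\P^1$, we find that
\[
[W_{k'};\mu]=[W\times\P^1;x_{O(n)}\mu]=n[W\times\P^1;x_{O(1)}\mu]=n[W;\mu],
\]
since the terms divisible by $x_{O(1)}^2$ vanish by (Sect). So base change followed by push-forward is multiplication by $n$.

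For a prime $\ell$, let $k_\ell$ be the union of the extensions $k'$ of $\ell$-power degree. Cycles and relations are finitely presented, so the groups over $k_\ell$ are the colimits of the groups over the fields $k'$. As $k_\ell$ is infinite, the kernel and cokernel of the forgetful map over $k$ are $\ell$-primary torsion. This holds for every $\ell$, so both vanish.
\end{proof}

\section{Pull-back maps}\label{sec:Pullback}
For a morphism $g:X'\to X$ of quasi-projective $k$-schemes, set
\[
g^*[W;\mu]=[W\times_XX';\mu],\qquad[W;\mu]\cdot[W';\mu']=[W\times_XW';\mu\mu'].
\]
These formulas respect (Sect) and (FGL), and hence (Dim) by lemma~\ref{lem:Dim}. They make $X\mapsto\Omega^*(X;\0)$ a contravariant functor to commutative graded $\L_*$-algebras. Composition defines push-forward maps for projective quasi-smooth morphisms. The projection formula, and base change in derived fiber squares, already hold on cycles.

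Now take $X\in\Sm_k$, and write $\Omega^*(X)$ for $\Omega_*(X)$ graded by codimension. The definition of this group in \cite[\S2.4]{LM} is that of $\Omega^*(X;\{X\})$, with (Dim) replaced by the stronger relation
\begin{equation}\label{eqn:LMDim}
(Y\to X,\pi^*L_1,\ldots,\pi^*L_m,M_1,\ldots,M_s)=0,
\end{equation}
imposed whenever $\pi:Y\to Z$ is a smooth morphism in $\Sm_k$ and $m>\dim Z$. This relation holds in $\Omega^*(X;\0)$, because its left-hand side is the push-forward of $\pi^*(Z,L_1,\ldots,L_m)\cdot(Y,M_1,\ldots,M_s)$. If $X\in\sS$, the generators of $\Omega^*(X;\sS)$ are the cycles of Levine and Morel that are transverse, in the usual sense, to each $S\in\sS$.

\begin{theorem}\label{thm:Transverse}
Let $k$ be any field, let $X$ be in $\Sm_k$ and let $\sS$ be a finite set of smooth locally closed subschemes of $X$, with $X\in\sS$. Then the maps
\[
\Omega^*(X;\sS)\to\Omega^*(X)\to\Omega^*(X;\0)
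\]
are isomorphisms.
\end{theorem}

\begin{proof}
The composition is an isomorphism by theorem~\ref{thm:Moving}. For $\sS=\{X\}$ the first map is surjective. Hence the second map is an isomorphism, and then so is the first, for every $\sS$.
\end{proof}

Call two morphisms to $X$ in $\Sm_k$ {\em transverse} if their derived fiber product is smooth.

\begin{proposition}\label{prop:Pullback}
There is a unique way to make $\Omega^*$ a contravariant functor from $\Sm_k$ to $\L_*$-modules so that
\[
g^*(Y\to X,L_1,\ldots,L_m)=(Y\times_XX'\to X',L_1,\ldots,L_m)
\]
whenever $Y\to X$ is transverse to $g:X'\to X$. This functor takes values in commutative graded $\L_*$-algebras, and satisfies the projection formula and base change for transverse squares.
\end{proposition}

\begin{proof}
For existence, transport the structure from $\Omega^*(-;\0)$. For uniqueness, factor $g$ as its graph followed by a smooth projection. Every cycle is transverse to the projection, and the cycles transverse to the graph generate $\Omega^*(X'\times X)$ by theorem~\ref{thm:Transverse}.
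\end{proof}

Let $k_0$ be the prime field of $k$. Since $k_0$ is perfect, $k$ is the filtered union of its smooth $k_0$-subalgebras $R$. Each $X\in\Sm_k$ has compatible models $X_R$, smooth and quasi-projective over $R$, for all large $R$; these lie in $\Sm_{k_0}$.

\begin{proposition}\label{prop:Continuity}
There is a natural isomorphism $\Omega^*(X)\cong\colim_R\Omega^*(X_R)$, where the left-hand side is formed over $k$ and the right-hand side over $k_0$.
\end{proposition}

\begin{proof}
By theorem~\ref{thm:Transverse} we may replace each group by $\Omega^*(-;\0)$, whose definition does not involve the base field. A cycle over $X$, a section of a line bundle on it, or an equivalence of cycles descends to some $X_R$, uniquely after enlarging $R$. Base change and descent thus give mutually inverse maps on generators. They respect (Sect) and (FGL), and hence (Dim) by lemma~\ref{lem:Dim}.
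\end{proof}

\begin{remark}\label{rem:Prime}
Vector bundles and their torsors also descend to some $X_R$. So the projective bundle formula and the extended homotopy property hold over $k$ as soon as they hold over $k_0$. Levine and Morel prove both for a field that admits resolution in their sense \cite[\S\S3.5, 3.6]{LM}. Such resolution over $\mathbb F_p$ alone therefore makes $\Omega^*$ an oriented cohomology theory over every field of characteristic $p$, perfect or not. Likewise, since $\mathrm{MGL}^{2*,*}$ commutes with these limits \cite[appendix A]{Ho}, a natural isomorphism $\Omega^*\cong\mathrm{MGL}^{2*,*}$ on $\Sm_{k_0}$ gives one on $\Sm_k$.
\end{remark}

\section{Pseudo-divisors}\label{sec:Pseudo}
The field $k$ is arbitrary. From now on, divisors are effective Cartier divisors and preimages are the usual ones. As in \cite{Le}, the faces of a simple normal crossing divisor are required to be smooth over $k$.

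\subsection{Admissible cycles}
We recall the definitions of \cite[\S1]{Le}. A pseudo-divisor on $X$ is a line bundle with a section. Fix pseudo-divisors $D_1,\ldots,D_r$, and let $J_s\subset X$ be the zero scheme of the first $s$ sections. A smooth irreducible $X$-scheme $Y$ is {\em admissible} if the preimage of each $J_s$ is either $Y$ or a simple normal crossing divisor, possibly empty. We let $\partial Y$ be the support of the first of these preimages that differs from $Y$, and put $\partial Y=\0$ if there is none. For reducible $Y$, one works component by component. A smooth divisor $Z\subset Y$ is {\em in good position} if $Z+\partial Y$ has simple normal crossings; it is then admissible.

The group $\Omega_*(X)_{D_*}$ is generated by the admissible cycles. Its relations are \eqref{eqn:LMDim}, (FGL), and (Sect) for smooth divisors in good position. The same notation is used for $X$-schemes, and these groups have projective push-forwards and first Chern class operators $\cn(L)$.

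Let $Y\in\Sm_k$ be admissible. A cycle over $Y$ that is transverse to the faces of $\partial Y$ is admissible, and a smooth divisor on it that is also transverse to these faces is in good position. Theorem~\ref{thm:Transverse} therefore gives an $\L_*$-linear section
\[
\sigma_Y:\Omega_*(Y)\to\Omega_*(Y)_{D_*}
\]
of the forgetful map, which is the identity on transverse cycles. It commutes with the operators $\cn(L)$ and with smooth projective push-forward. If $i:Z\to Y$ is a smooth divisor in good position, then
\begin{equation}\label{eqn:Sigma}
\cn(O(Z))\sigma_Y(\alpha)=i_*\sigma_Z(i^*\alpha).
\end{equation}
Indeed, by theorem~\ref{thm:Transverse} we may take $\alpha$ to be a cycle transverse to all faces of $Z+\partial Y$. Its restriction to $Z$ is then transverse to the faces of $\partial Z$, and \eqref{eqn:Sigma} is an instance of (Sect).

\subsection{Deformation diagrams}\label{subsec:Deformation}
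Let $P\in\Sm_k$ be admissible, and let $C\subset P$ be a smooth, nowhere dense closed subscheme having normal crossings with $\partial P$. Let $M=M(P,C)$ be the blow-up of $P\times\P^1$ along $C\times0$. Its fiber over $\infty$ is $P$. Its fiber over $0$ is $\tilde P+N$, where $\tilde P=\Bl_CP$ and $N$ is the exceptional divisor. Let $\pi:\tilde P\to P$ and $\nu:N\to C\subset P$ be the projections. Then $M$ is admissible, and $P$, $\tilde P$ and $N$ are in good position.

We have $O(P)\cong O(N)\otimes O(\tilde P)$. Apply (FGL) and \eqref{eqn:Sigma} to $\alpha\in\Omega_*(M)$, and push forward to $P$. This gives
\begin{equation}\label{eqn:Deformation}
\sigma_P(\alpha_{|P})=\pi_*\sigma_{\tilde P}(\alpha_{|\tilde P})+\nu_*U\big(\cn(O(N)),\cn(O(\tilde P))\big)\sigma_N(\alpha_{|N}).
\end{equation}
For $r=0$, this is an identity in $\Omega_*(P)$, with all the maps $\sigma$ equal to the identity.

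Suppose that $W\to P$ is a projective morphism in $\Sm_k$ for which the preimage $C_W$ of $C$ is a smooth divisor. Then $W$ lifts to $\tilde P$, and there is a morphism $M(W,C_W)\to M$. The divisor $N$ pulls back to the exceptional divisor, so $\tilde P$ pulls back to the strict transform of $W\times0$. Hence the class $\alpha=[M(W,C_W)\to M]$ satisfies
\begin{equation}\label{eqn:Extension}
\alpha_{|P}=[W\to P],\qquad\alpha_{|\tilde P}=[W\to\tilde P].
\end{equation}
The same holds with line bundles on $W$ inserted.

\begin{lemma}\label{lem:BlowUp}
Let $C$ be the intersection of two transverse smooth divisors on $P\in\Sm_k$. Let $j:E\to\tilde P$ be the exceptional divisor, with projection $p:E\to C$. Then $\pi_*:\Omega_*(\tilde P)\to\Omega_*(P)$ is surjective, and its kernel is $j_*(\ker p_*)$.
\end{lemma}

\begin{proof}
We use \eqref{eqn:Deformation} with $r=0$. Let $i:C\to P$ be the inclusion. Taking $\alpha$ pulled back from $P$ shows that the images of $\pi_*$ and $i_*$ generate $\Omega_*(P)$. As $p$ has a section, $\pi_*$ is surjective.

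Let $\beta$ be in $\ker\pi_*$. Represent $\beta$ by cycles transverse to $E$. Then \eqref{eqn:Extension} gives $\alpha\in\Omega_*(M)$ with $\alpha_{|P}=\pi_*\beta=0$ and $\alpha_{|\tilde P}=\beta$. Pull $\alpha$ back along $M(\tilde P,E)\to M$, and apply \eqref{eqn:Deformation} to the pair $(\tilde P,E)$. We find that $\beta=j_*\gamma$ for some $\gamma\in\Omega_*(E)$.

Let $L_1,L_2$ be the line bundles of the two divisors, and let $\sQ$ be the universal quotient on $\bar p:\P(L_1\oplus L_2)\to P$. We claim that
\begin{equation}\label{eqn:Excess}
\pi^*i_*\delta=j_*\big(\cn(\sQ)p^*\delta\big),\qquad\delta\in\Omega_*(C).
\end{equation}
The blow-up $\tilde P$ is the zero locus of a section of $\sQ$ that vanishes on $E=\bar p^{-1}(C)$. So the derived fiber product $V=\tilde P\times_PC$ is the derived zero locus of the zero section of $\sQ$ on $E$, that is, the trivial square-zero extension of $E$ by $\sQ^\vee[1]$. The projection $V\to\tilde P$ is given by $j$ and a derivation $\xi$ with values in $\sQ^\vee[1]$. Let $\tau$ be a section of $O_{\P^1}(1)$ with divisor $0$. Then $\tau\xi$ defines a map to $\tilde P$ from the trivial square-zero extension of $E\times\P^1$ by $\sQ^\vee\boxtimes O_{\P^1}(1)[1]$. After base change along a cycle over $C$, the fibers over $\infty$ and $0$ represent the two sides of \eqref{eqn:Excess}, and they are equal by (Sect).

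Next, $\epsilon=\bar p_*\cn(\sQ)(1)$ is a unit in $\Omega^*(P)$. Indeed, $\sQ=L_1(1)\otimes L_2$, and $L_1(1)$ has a section with zero locus $\P(L_2)=P$, so that
\[
\epsilon=\cn(L_2)\bar p_*1+U\big(\cn(L_1\otimes L_2^{-1}),\cn(L_2)\big)(1)
\]
differs from $1$ by a nilpotent element. Put $\delta=i^*\epsilon^{-1}\cdot p_*\gamma$. Then $i_*\delta=\epsilon^{-1}\pi_*\beta=0$. By \eqref{eqn:Excess}, the element $\gamma'=\gamma-\cn(\sQ)p^*\delta$ satisfies $j_*\gamma'=\beta$, and $p_*\gamma'=p_*\gamma-i^*\epsilon\cdot\delta=0$.
\end{proof}

\subsection{Blowing up faces}\label{subsec:Faces}
Let $\Delta$ be a reduced simple normal crossing divisor on a smooth scheme. A {\em face blow-up} is the blow-up of the intersection of two components of $\Delta$; one then replaces $\Delta$ by its reduced total transform. We use two procedures.

\smallskip\noindent
{\em Principalization} \cite{Go}. Let $D,D'$ be divisors supported on $\Delta$. There is a finite sequence of face blow-ups, with centers over the locus where $D\cap D'$ is not a divisor, after which $D\cap D'$ becomes a divisor.

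\smallskip\noindent
{\em Straightening.} Let $\Delta_X$ be a reduced simple normal crossing divisor on an irreducible $X\in\Sm_k$. Let $(W\to X,L_1,\ldots,L_m)$ be a cycle with $W$ smooth and irreducible, not mapping into $\Delta_X$, and let $W_1,\ldots,W_n$ be the components of a simple normal crossing divisor on $W$. Choose an ambient space carrying the $L_j$ and the $O(W_i)$, and take the standard liftings for $W_1,\ldots,W_n$ in turn. This embeds $W$ in a scheme $P_0$, smooth and projective over $X$. It has divisors $Z_i$ with $Z_{i|W}=W_i$, and these form a simple normal crossing divisor $\Delta$ together with the preimage of $\Delta_X$.

If a component $G\neq Z_i$ of $\Delta$ contains $W_i$, blow up $G\cap Z_i$. The preimage of this center in $W$ is $W_i$, so $W$ lifts to the blow-up. The strict transform of $Z_i$ misses $W$, that of $G$ restricts to $G_{|W}-W_i$, and the exceptional divisor restricts to $W_i$. We take the exceptional component meeting $W$ as the new $Z_i$. The multiplicity of $W_i$ in $\Delta_{|W}$ has dropped by one, and those of the other $W_j$ are unchanged. We thus arrive at a sequence $P_N\to\cdots\to P_0$ such that, on $P_N$, the only component of $\Delta$ containing $W_i$ is $Z_i$.

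All the centers lie over $\Delta_X$. This follows by induction, since a component of $\Delta$ that does not lie over $\Delta_X$ is either one of the $Z_j$ or disjoint from $W$, and so cannot be $G$.

\subsection{The forgetful maps}

\begin{theorem}\label{thm:Pseudo}
Let $k$ be any field and let $D_1,\ldots,D_r$ be pseudo-divisors on $X\in\Sm_k$. Suppose that one of the following holds.\\
(a) $X$ is admissible.\\
(b) On each component of $X$, the sum of those $D_i$ whose section is not identically zero is a simple normal crossing divisor.\\
Then the forgetful maps \eqref{eqn:Forget} are isomorphisms.
\end{theorem}

\begin{proof}
Both hypotheses pass to $D_1,\ldots,D_s$ for $s\le r$, so it suffices to treat $\Omega_*(X)_{D_*}\to\Omega_*(X)$. In each case we take $X$ irreducible and use induction on $\dim X$.

In case (a), we must show that $\sigma_X$ is surjective. For admissible $P$, let $I(P)\subset\Omega_*(P)_{D_*}$ be the submodule generated by the cycles that map into $\partial P$.

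\medskip\noindent
{\em Step 1:} $I(X)\subset\im\sigma_X$. Let $G$ be a component of $\partial X$. By induction and theorem~\ref{thm:Transverse}, $\Omega_*(G)_{D_*}$ is generated by cycles $(W\to G,L_1,\ldots,L_m)$ that are transverse to all faces of $\partial X$ contained in $G$. Embed such a $W$ in an ambient space $P$ over $X$ carrying the $L_j$. Then $W$ has normal crossings with $\partial P$.

Apply \eqref{eqn:Deformation} with $C=W$, and with $\alpha$ the class of the strict transform of $W\times\P^1$. This strict transform misses $\tilde P$ and meets $N$ transversely in a section of $N\to W$. Since $\partial N$ is pulled back from $W$, the section is transverse to the faces of $\partial N$. As $O(\tilde P)$ is trivial on the section and $U(u,0)=1$, we obtain $\sigma_P[W\to P]=[W\to P]$ in $\Omega_*(P)_{D_*}$. Now apply the $\cn(L_j)$ and push forward to $X$.

\medskip\noindent
{\em Step 2:} $\Omega_*(X)_{D_*}=\im\sigma_X+I(X)$. Let $(W\to X,L_1,\ldots,L_m)$ be an admissible cycle, with $W$ irreducible and not mapping into $\partial X$. Straighten it with respect to $\Delta_X=\partial X$ and the components $W_i$ of $\partial W$. All the $P_l$ are admissible. Each component of $\Delta$ restricts to a divisor supported on $\partial W$, so on $P_N$ only the $Z_i$ meet $W$. Hence $W$ is transverse to the faces of $\partial P_N$, and $\sigma_{P_N}[W\to P_N]=[W\to P_N]$.

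The center of $\pi:P_{l+1}\to P_l$ lies in $\partial P_l$. By \eqref{eqn:Deformation} and \eqref{eqn:Extension},
\[
\sigma_{P_l}[W\to P_l]\equiv\pi_*\sigma_{P_{l+1}}[W\to P_{l+1}]\mod I(P_l).
\]
Since $\pi_*I(P_{l+1})\subset I(P_l)$, it follows that $\sigma_{P_0}[W\to P_0]\equiv[W\to P_0]$ modulo $I(P_0)$. Applying the $\cn(L_j)$ and pushing forward to $X$ completes this step, and with it case (a).

\medskip
In case (b), let $\Delta_X$ be a reduced simple normal crossing divisor containing the supports of the $D_i$ that are divisors. Principalizing $J_{s-1}\cap D_s$ for each $s$ in turn, we reach an admissible scheme by face blow-ups. We argue by a second induction, on their number, starting from case (a). Let $\pi:\tilde X\to X$ be the first blow-up, with center $C$ and exceptional divisor $E$. The theorem then holds for $\tilde X$. By induction on the dimension, it also holds for $E$, for $C$, and for the components of $\Delta_X$ and their strict transforms.

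\medskip\noindent
{\em Step 3:} $\pi_*:\Omega_*(\tilde X)_{D_*}\to\Omega_*(X)_{D_*}$ is surjective. Let $\eta=(W\to X,L_1,\ldots,L_m)$ be admissible, with $W$ irreducible. Suppose first that $W$ maps to a component $G$ of $\Delta_X$. The strict transform $\tilde G\to G$ is an isomorphism or a blow-up as in lemma~\ref{lem:BlowUp}. So $\Omega_*(\tilde G)_{D_*}\to\Omega_*(G)_{D_*}$ is surjective, and $\eta$ is in the image of $\pi_*$.

Otherwise, straighten $\eta$ with respect to $\Delta_X$ and the components of $\partial W$. We claim that each $J_s\neq X$ pulls back to a divisor on $P_N$ near each point $w\in W$. Its ideal at $w$ is generated by monomials $z^{a_l}y^{b_l}$, where the $z$ are equations for the $Z_i$ through $w$, and the $y$ are equations for the other components of $\Delta$ through $w$. In the factorial local ring $O_{W,w}$, each $y$ is a non-zero non-unit, divisible by none of the primes $z$. As $W$ is admissible, our monomials generate an ideal of the form $(z^a)$ in this ring, and one of them, say the $l$th, must be a generator. It follows that $b_l=0$ and that $a_l\le a_{l'}$ for all $l'$, which proves the claim.

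Principalization now gives an admissible $P'\to P_N$ that is an isomorphism near $W$, so $\eta$ comes from $\Omega_*(P')_{D_*}$. Principalizing the preimage of $C$ gives an admissible $P''\to P'$ that maps to $\tilde X$. By case (a) and lemma~\ref{lem:BlowUp}, $\Omega_*(P'')_{D_*}\to\Omega_*(P')_{D_*}$ is surjective. Thus $\eta$ is again in the image of $\pi_*$.

\medskip\noindent
{\em Step 4:} Conclusion. Identify the refined and unrefined groups of $\tilde X$, $E$ and $C$, and consider
\[
\Omega_*(\tilde X)\to\Omega_*(X)_{D_*}\to\Omega_*(X).
\]
The first map is surjective by step 3. It kills $j_*(\ker p_*)$, because $\pi\circ j$ factors through $p$. By lemma~\ref{lem:BlowUp}, the composition is surjective with exactly this kernel. Hence the second map is an isomorphism.
\end{proof}

\section{The intersection map}\label{sec:Intersection}
Let $D=\sum_{i=1}^mn_iE_i$ be a simple normal crossing divisor on $X\in\Sm_k$, with irreducible components $E_i$. As in \cite[\S3.1]{LM}, write the formal sum of the $n_i\cdot_Fu_i$ as $\sum_Ju^JF_J$. Here $J$ runs over the non-empty subsets of $\{1,\ldots,m\}$, $u^J=\prod_{i\in J}u_i$, and $F_J$ involves only the $u_i$ with $i\in J$. Let $i_J$ and $\iota^J$ be the inclusions of $\cap_{i\in J}E_i$ in $X$ and in $|D|$. We define $D(-):\Omega_*(X)\to\Omega_{*-1}(|D|)$ by
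\[
D(\alpha)=\sum_J\iota^J_*F_J\big(\cn(O(E_1)),\ldots,\cn(O(E_m))\big)(i_J^*\alpha).
\]

\begin{proposition}
Over any field, $D(-)$ is the unique $\L_*$-linear map that sends each cycle $(f:Y\to X,L_1,\ldots,L_s)$, transverse to the faces of $D$, to the push-forward of $\cn(L_1)\cdots\cn(L_s)[f^*D\to|f^*D|]$. Its composition with the push-forward to $X$ is $\cn(O(D))$. In characteristic zero it is the map of \cite[definition 6.1]{Le}.
\end{proposition}

\begin{proof}
On a transverse cycle, each $i_J^*$ is given by the fiber product. The resulting sum is the formula for the divisor class in \cite[lemma 1.13]{Le}, whose proof uses only the defining relations. Uniqueness follows from theorem~\ref{thm:Transverse}. So does the last assertion, since Levine's map has the same values on transverse cycles. Finally, (Sect) gives $i_{J*}i_J^*=\prod_{i\in J}\cn(O(E_i))$, and (FGL) then gives the second assertion.
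\end{proof}

We end by showing that the normal crossing hypothesis cannot be dropped.

\begin{example}\label{ex:Imperfect}
Let $k$ be imperfect of characteristic $p$, take $a\in k\setminus k^p$, and let $D\subset X=\P^1$ be the closed point $t^p=a$. The function field of a smooth $k$-variety is separable over $k$, so no non-empty smooth $k$-scheme maps to $D$. If $f:Y\to X$ is projective and surjective, then $f^*D$ is non-empty and has no smooth component, so $Y$ is not admissible. Therefore the natural surjection $\Omega_1(X)\to\mathrm{CH}_1(X)=\Z$ vanishes on the image of $\Omega_1(X)_D$, and the forgetful map is not surjective, even with rational coefficients.

Moreover, $\Omega_*(|D|)=0$, while $\cn(O(D))(1_X)$ has degree $p$. So there is no intersection map for $D$ that lifts $\cn(O(D))$.
\end{example}

\begin{remark}\label{rem:Alteration}
Let $k$ be infinite of characteristic $p$, and let $D$ be any divisor on an irreducible $X\in\Sm_k$. Suppose that $\Omega_*(X)_D\to\Omega_*(X)$ is surjective. Then some admissible cycle has image $e[X]$ in $\mathrm{CH}_*(X)$, with $e$ prime to $p$. Write its line bundles as differences of very ample ones, and cut by general sections. This yields a smooth alteration of $X$, of degree prime to $p$, on which $D$ becomes a simple normal crossing divisor. Thus over a perfect field, removing the hypothesis on $D$ requires a form of resolution of singularities.
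\end{remark}

\begin{thebibliography}{99}

\bibitem{AnAmple} T.~Annala, {\em Ample line bundles, global generation and $K_0$ on quasi-projective derived schemes}, arXiv:1902.08331.

\bibitem{AnBase} T.~Annala, {\em Base independent algebraic cobordism}, arXiv:2012.08814.

\bibitem{AnSpivak} T.~Annala, {\em Algebraic Spivak's theorem and applications}, arXiv:2101.04162.

\bibitem{Bu} J.~Buchanan, {\em Algebraic cobordism and the Lazard ring}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem{CD} X.~Chen and H.~Ding, {\em Comparison of Lazard ring and diagonal of algebraic cobordism}, arXiv:2612.15456.

\bibitem{Go} R.~Goward, {\em A simple algorithm for principalization of monomial ideals}, Trans. Amer. Math. Soc. {\bf 357} (2005), 4805--4812.

\bibitem{Hi} H.~Hironaka, {\em Smoothing of algebraic cycles of small dimensions}, Amer. J. Math. {\bf 90} (1968), 1--54.

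\bibitem{Ho} M.~Hoyois, {\em From algebraic cobordism to motivic cohomology}, J. Reine Angew. Math. {\bf 702} (2015), 173--226.

\bibitem{KR} A.~Khan and D.~Rydh, {\em Virtual Cartier divisors and blow-ups}, arXiv:1802.05702.

\bibitem{KV} J.~Koll\'ar and C.~Voisin, {\em Flat pushforwards of Chern classes and the smoothability of cycles below the middle dimension}, Ann. of Math. (2) {\bf 200} (2024), 771--797.

\bibitem{Le} M.~Levine, {\em Intersection theory in algebraic cobordism}, arXiv:1512.08911.

\bibitem{LM} M.~Levine and F.~Morel, {\em Algebraic cobordism}, Springer Monographs in Mathematics, Springer, Berlin, 2007.

\bibitem{LP} M.~Levine and R.~Pandharipande, {\em Algebraic cobordism revisited}, Invent. Math. {\bf 176} (2009), 63--130.

\bibitem{LS} P.~Lowrey and T.~Sch\"urg, {\em Derived algebraic cobordism}, J. Inst. Math. Jussieu {\bf 15} (2016), 407--443.

\bibitem{Lu} J.~Lurie, {\em Spectral algebraic geometry}, book draft, 2018.

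\end{thebibliography}

\end{document}
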